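\documentclass[a4paper]{amsart}
\usepackage[utf8]{inputenc}
\usepackage{amssymb,amsthm,mathtools}
\usepackage[left=3cm,right=3cm]{geometry}
\usepackage{hyperref}

\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\D}{\mathbb D}
\newcommand{\mc}{\mathcal}
\newcommand{\pd}{\partial}
\newcommand{\ddb}{\sqrt{-1}\,\partial\bar\partial}
\newcommand{\hB}{\widehat B}
\newcommand{\av}[1]{\langle #1\rangle_f}
\newcommand{\Spec}{\operatorname{Spec}}
\renewcommand{\phi}{\varphi}
\renewcommand{\ge}{\geqslant}
\renewcommand{\le}{\leqslant}
\numberwithin{equation}{section}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem*{theorem*}{Theorem}
\newtheorem{conjecture}[theorem]{Conjecture}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{question}[theorem]{Question}
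\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}

\begin{document}
\title[Complete Hermitian Manifolds with Positive Griffiths Curvature]{On Complete Hermitian Manifolds\\ with Positive Griffiths Curvature}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{Primary 53C55, Secondary 32Q30, 32E10}
\keywords{Griffiths positivity, uniformization, holomorphic discs}

\begin{abstract}
We prove that a noncompact weakly pseudoconvex $n$-fold carrying a complete Hermitian metric of positive Griffiths curvature is a quasi-affine algebraic variety diffeomorphic to $\R^{2n}$. For $n=2$ it is biholomorphic to $\C^2$. The metric need not be K\"ahler, and nothing is assumed about the growth of its curvature, torsion or volume. The proof rests on an integral inequality that substitutes for the Laplacian comparison theorem, on the second variation of holomorphic discs, and on a representation of loops by polynomial curves of bounded degree.
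\end{abstract}
\maketitle

\section{Introduction \& Background}\label{sec:intro}

A complete open manifold of positive curvature is expected to look like Euclidean space. In Riemannian geometry this is the theorem of Gromoll and Meyer~\cite{GM}: positive sectional curvature forces the manifold to be diffeomorphic to $\R^n$.

In complex geometry the compact case came first. By the theorems of Mori~\cite{Mori} and Siu and Yau~\cite{SY}, a compact K\"ahler manifold of positive bisectional curvature is $\C P^n$. Yau conjectured that a complete noncompact one is $\C^n$. In 1984, Mok~\cite{Mok} showed that such a manifold is affine algebraic if it has maximal volume growth and quadratic curvature decay, and Demailly~\cite{De85} gave a general criterion for algebraicity. Under maximal volume growth the conjecture was proved by Chen, Tang and Zhu~\cite{CTZ} and Chau and Tam~\cite{CT} with further assumptions, and by Liu~\cite{Liu19} without them. Datar, Pingali and Seshadri~\cite{DPS} and Wu~\cite{Wu} treated surfaces that have a Lipschitz plurisubharmonic exhaustion and satisfy topological conditions. A recent preprint settles the K\"ahler case by means of the K\"ahler-Ricci flow.

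\begin{theorem}[{OpenAI \cite[Theorem 1.1]{OAI}}]\label{thm:kahler}
A complete noncompact K\"ahler manifold of positive bisectional curvature is biholomorphic to $\C^n$.
\end{theorem}

For a Hermitian metric the corresponding condition is Griffiths positivity of the Chern curvature. Mori's theorem uses only ampleness of the tangent bundle, so it covers this case as well. Ustinovskiy~\cite{Us19,Us20} started a program of extending the rest of the compact K\"ahler theory to Hermitian metrics, and proved a structure theorem under Griffiths semipositivity using the torsion-twisted connection. The natural noncompact goal of such a program is the following.

\begin{conjecture}[Hermitian form of Yau's conjecture]\label{conj:yau}
A complete noncompact Hermitian manifold of positive Griffiths curvature is biholomorphic to $\C^n$.
\end{conjecture}

The obstacle is torsion. The Laplacian comparison theorems of Hermitian geometry assume bounds on it~\cite{Yu,MWY}. Yet even a complete Chern-flat metric can have torsion of arbitrarily fast growth~\cite{MWY,LWY}, and so can a positively curved one (Example~\ref{ex:wild}). Volume comparison and heat kernel estimates are therefore unavailable, and there is no known way to start a curvature flow. Even the following question is unclear.

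\begin{question}\label{q:main}
Without bounds on curvature and torsion, does positivity of the Griffiths curvature determine the topology of a complete manifold? Does it make the manifold algebraic?
\end{question}

We answer both parts for \emph{weakly pseudoconvex} manifolds, that is, those with a smooth plurisubharmonic exhaustion function. This class contains all Stein manifolds. The exhaustion is not required to have any relation to the metric.

\begin{theorem*}[Theorem~\ref{thm:main}]
Let $(M,g)$ be a complete, connected, noncompact Hermitian manifold of dimension $n$ with positive Griffiths curvature. Assume that $M$ is weakly pseudoconvex. Then
\begin{enumerate}
\item[(i)] $M$ is Stein and biholomorphic to a Zariski open subset of an affine algebraic variety;
\item[(ii)] $M$ is diffeomorphic to $\R^{2n}$;
\item[(iii)] if $n\le2$, then $M$ is biholomorphic to $\C^n$.
\end{enumerate}
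\end{theorem*}

Parts (i) and (ii) are Hermitian counterparts of the theorems of Mok and of Gromoll and Meyer. Part (iii) proves Conjecture~\ref{conj:yau} for weakly pseudoconvex surfaces. We do not prove the full conjecture: pseudoconvexity is an assumption, and for $n\ge3$ we obtain a diffeomorphism with $\C^n$, not a biholomorphism. For K\"ahler metrics Theorem~\ref{thm:kahler} says more. We do not use it.

The proof has three main ingredients.
\begin{enumerate}
\item[1.] A Hardy-type inequality in which the torsion cancels (Lemma~\ref{lm:hardy}). It produces cutoff functions and a mean value inequality with only logarithmic losses (Theorem~\ref{thm:cutoff}).
\item[2.] A comparison of the growth of holomorphic coordinates with the size of holomorphic discs (Theorem~\ref{thm:scale}). It singles out an algebra of functions that plays the role of the polynomials.
\item[3.] A deformation of polynomial curves that drags one point around an arbitrary loop while a second point barely moves (Theorem~\ref{thm:loops}). As a result the loop space of $M$ has homology in only finitely many degrees, which forces $M$ to be contractible.
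\end{enumerate}

Several ideas are borrowed. Section~\ref{sec:distance} adapts K\"ahler arguments of Greene and Wu~\cite{GW} and Liu~\cite{Liu16} to the torsion-twisted connection of~\cite{Us19}; see~\cite{YZ} for an earlier non-K\"ahler three circle theorem. Second variation of discs along frames that are unitary on the boundary was used by Du, Guo and Xie~\cite{DGX} to construct rational curves; see also~\cite{LSWZ,OAI}. Section~\ref{sec:algebra} follows the general plan of~\cite{Mok,De85}. The boundary estimate in Lemma~\ref{lm:section} follows Guan's proof of Saitoh's conjecture~\cite{Guan}, and the last topological step is due to Serre~\cite{Serre}.

Section~\ref{sec:notations} fixes notations and lists the standard results we need. Sections~\ref{sec:distance}, \ref{sec:laplacian} and~\ref{sec:discs} treat the distance function, the Chern Laplacian and holomorphic discs. Section~\ref{sec:algebra} constructs the algebraic structure, and Section~\ref{sec:main} completes the proof.

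\section{Notations}\label{sec:notations}

We identify $TM$ with $T^{1,0}M$ and measure lengths by $|v|^2=g_{i\bar j}v^i\bar v^j$. We write $\omega=\sqrt{-1}g_{i\bar j}dz^i\wedge d\bar z^j$ and $dV=\det(g_{i\bar j})\,d\lambda$, where $d\lambda$ is the Lebesgue measure. The Chern Laplacian is $\Delta=g^{i\bar j}\pd_i\pd_{\bar j}$. Let $\nabla$ be the Chern connection, $T$ its torsion and $\Omega$ its curvature. The \emph{torsion-twisted connection} is $\nabla^T_XY=\nabla_XY-T(X,Y)=\nabla_YX+[X,Y]$.

\begin{definition}
The metric $g$ has \emph{positive Griffiths curvature} if $\Omega(\xi,\bar\xi,\eta,\bar\eta)>0$ for all nonzero $\xi,\eta\in T^{1,0}_yM$ and all $y\in M$.
\end{definition}

In this case the logarithm of the norm of a holomorphic covector field is plurisubharmonic (psh), and the Chern-Ricci form $\rho$ is a K\"ahler form. For a local nonvanishing holomorphic section $\sigma$ of the canonical bundle $K_M$ we have $\ddb\log|\sigma|^2=\rho$. In a unitary frame the two scalar curvatures are $s=\sum\Omega_{i\bar ij\bar j}$ and $\hat s=\sum\Omega_{i\bar jj\bar i}$. Averaging $\Omega(\xi,\bar\xi,\xi,\bar\xi)$ over the unit sphere gives
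\begin{equation}\label{eq:scalars}
s+\hat s\ge0 .
\end{equation}

\begin{example}\label{ex:wild}
Let $a_j=(j,0,\dots,0)\in\C^n$, $n\ge2$, let $0<\epsilon_j\le1$, and put
\[
\psi=\frac12\log(1+|z|^2)+\sum_{j\ge1}2^{-j-1}\log\frac{\epsilon_j+|z-a_j|^2}{2+j^2}.
\]
The function $\psi$ is strictly psh and $\psi\le\log(1+|z|^2)$. Hence $e^{-\psi}g_{\rm Eucl}$ is complete and has positive Griffiths curvature. If $\epsilon_j\to0$ quickly, its curvature and torsion near $a_j$ grow as fast as we wish.
\end{example}

Fix $o\in M$. We denote by $B(y,r)$ the closed metric ball, and set $B_R=B(o,R)$. Let $\hB_R$ be the holomorphically convex hull of $B_R$, and $\|F\|_R=\max_{B_R}|F|$. On a Stein manifold $\hB_R$ is compact and connected, and a psh function on $M$ has the same maximum on $B_R$ and on $\hB_R$. For a holomorphic map $h\colon M\to\C^n$ we put
\[
d^nh=dh_1\wedge\dots\wedge dh_n,\qquad J_h=|d^nh| .
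\]
A \emph{disc} is a holomorphic map $f\colon\overline\D\to M$, smooth up to the boundary. The mean of $u\circ f$ over $\pd\D$ is denoted by $\av u$, and $\mc D(R)$ is the set of discs in $\hB_R$ with $f(0)=o$. We write $\D(a,t)=\{|\zeta-a|<t\}\subset\C$. Constants $c,C>0$ may depend on $(M,g,o)$ and change from line to line.

We use two standard forms of the $L^2$ method~\cite{De12,GZ}. The first is H\"ormander's theorem with logarithmic poles, combined in (b) with local Ohsawa-Takegoshi extension.

\begin{theorem}\label{thm:hormander}
Let $X\subset M$ be a Stein open set, $l\in\Z$, and $\psi$ a quasi-psh function on $X$ with $\Theta=(1-l)\rho+\ddb\psi\ge0$. Fix disjoint coordinate balls in $X$ centered at $y_1,\dots,y_k$. There is a constant $C$, depending only on these balls and on $l$, such that if $\Theta\ge C\omega$ on the balls, then
\begin{enumerate}
\item[(a)] for continuous $\psi$, any $1$-jets at $y_1,\dots,y_k$ are attained by some $\sigma\in H^0(X,K_M^l)$ with $\int_X|\sigma|^2e^{-\psi}dV<\infty$;
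\item[(b)] some $\sigma\in H^0(X,K_M^l)$ has $|\sigma(y_1)|=1$ and $\int_X|\sigma|^2e^{-\psi}dV\le Ce^{-\psi(y_1)}$.
\end{enumerate}
\end{theorem}

\begin{theorem}[Ohsawa-Takegoshi]\label{thm:ot}
Let $X$ be a Stein $n$-fold, $E$ a Nakano semipositive bundle and $\psi$ a psh function. Let $h\colon X\to\C^n$ be holomorphic, $h(y)=0$, $d^nh(y)\ne0$, and $\epsilon>0$. Any value at $y$ is attained by an $E$-valued holomorphic $n$-form $\sigma$ with
\[
\int_X|\sigma|^2e^{-\psi}(1+|h|^2)^{-n-\epsilon}dV\le C(n,\epsilon)\,\bigl|(\sigma/d^nh)(y)\bigr|^2e^{-\psi(y)} .
\]
\end{theorem}

\emph{From now on $(M,g)$ satisfies the assumptions of the main theorem.}

\section{Geometry of the Distance Function}\label{sec:distance}

In this section we show that variations governed by $\nabla^T$ produce no torsion terms in the second variation of length. Geodesics are those of the underlying Riemannian metric. We prove lower bounds for $\ddb$ of continuous functions by exhibiting smooth lower supports along holomorphic curves.

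\begin{lemma}\label{lm:variation}
Let $\gamma\colon[0,L]\to M$ be a unit speed geodesic. Let $y(\tau)\in M$ and $\mu(\tau)\in\C$ be holomorphic germs with $y(0)=\gamma(0)$ and $\mu(0)=1$. There is a variation $\gamma_\tau$ of $\gamma$, holomorphic in $\tau$, with $\gamma_\tau(0)=y(\tau)$, such that $V=\pd_\tau\gamma_\tau|_{\tau=0}$ satisfies $\nabla^T_{\dot\gamma}V=\mu'(0)\dot\gamma$ and
\[
\operatorname{length}(\gamma_\tau)=|\mu(\tau)|\Bigl(L-\frac{|\tau|^2}2\int_0^L\Omega(V,\overline V,\dot\gamma,\overline{\dot\gamma})\,dt\Bigr)+O(|\tau|^3).
\]
For each compact $K$ there is $c>0$ such that the integral is at least $c|y'(0)|^2$ whenever $y(0)\in K$, $L\ge1$ and $|\mu'(0)|\le c|y'(0)|$.
\end{lemma}
\begin{proof}
Extend $\dot\gamma(t)$ to a holomorphic vector field $\xi_t$ near $\gamma(t)$ with constant coefficients in a normal frame at $\gamma(t)$. Then $\nabla\xi_t=0$ at $\gamma(t)$, and in coordinates $x$ centered there
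\[
|\xi_t|^2=1-\Omega(x,\bar x,\dot\gamma,\overline{\dot\gamma})+O(|x|^3).
\]
The $2$-jet of $\xi_t$ is uniquely determined, so by a partition of unity in $t$ we may take $\xi_t$ smooth in $t$. Let $\gamma_\tau$ solve $\dot\gamma_\tau=\mu(\tau)\xi_t(\gamma_\tau)$ with $\gamma_\tau(0)=y(\tau)$. Both formulas follow. For the last claim, $T$ is bounded on the $1$-neighborhood of $K$, so the equation for $V$ keeps $|V|$ comparable to $|y'(0)|$ on $[0,1]$.
\end{proof}

\begin{proposition}\label{prop:stein}
There is a $1$-Lipschitz strictly psh function $\phi$ on $M$. In particular, $M$ is Stein.
\end{proposition}
\begin{proof}
Let $D_j$ be regular sublevel sets of a psh exhaustion, increasing to $M$. Let $d_j$ be the signed distance to $\pd D_j$, positive inside. Take $y$ in a compact set $K$, a minimal geodesic $\gamma$ from $y$ to $\pd D_j$ of length $L=d_j(y)$, and a germ $y(\tau)$ at $y$ with $y'(0)=v$. Apply Lemma~\ref{lm:variation} with $\mu=1+a\tau$ and $a=-g(v,\overline{\dot\gamma(0)})/L$. The first variation formula gives
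\[
g(V(L),\overline{\dot\gamma(L)})=g(v,\overline{\dot\gamma(0)})+aL=0 .
\]
So $V(L)$ is a complex tangent vector of $\pd D_j$, and the Levi form of $d_j$ is nonpositive on it. Now $d_j(y(\tau))\le\operatorname{length}(\gamma_\tau)+d_j(\gamma_\tau(L))$, with equality at $\tau=0$. For large $j$, the value of $\pd_\tau\pd_{\bar\tau}$ on the right side at $0$ is at most $|v|^2/(4L)-c|v|^2/2$. Hence a subsequential limit $\phi$ of the $1$-Lipschitz functions $d_j(o)-d_j$ is strictly psh. Adding a rapidly increasing convex function of the exhaustion, we get a continuous strictly psh exhaustion. Thus $M$ is Stein~\cite{Nar}.
\end{proof}

\begin{proposition}\label{prop:sup}
Let $u$ be a smooth psh function on $M$, and put $u_r(y)=\max_{B(y,r)}u$.
\begin{enumerate}
\item[(a)] The function $u_r(y)$ is continuous, psh in $y$, and convex in $\log r$.
\item[(b)] Let $r\ge2$ and let $W$ be a relatively compact open set. If $t\mapsto u_t(y)$ has slope at least $\alpha\ge0$ on $[r-1,r]$ for all $y\in W$, then $\ddb u_r\ge c(W)\alpha\,\omega$ on $W$.
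\end{enumerate}
\end{proposition}
\begin{proof}
The function $u_r(y)$ is locally Lipschitz in $(y,r)$. By the maximum principle $u_r(y)=u(\gamma(r))$ for some geodesic $\gamma$ starting at $y$. Lemma~\ref{lm:variation} gives
\[
u_{r|\mu(\tau)|}(y(\tau))\ge u(\gamma_\tau(r))-O(|\tau|^3),
\]
and $u(\gamma_\tau(r))$ is subharmonic in $\tau$. So $(y,\mu)\mapsto u_{|\mu|}(y)$ is psh on $M\times\C^*$, which proves (a). For (b) take $\mu=1$ and $|y'(0)|=1$. Then $\gamma_\tau$ has length at most $r-c|\tau|^2$, and therefore $u_r(y(\tau))\ge u(\gamma_\tau(r))+c\alpha|\tau|^2$.
\end{proof}

\begin{corollary}\label{cor:three}
For $F\in\mc O(M)$, the function $\log\max_{B(y,r)}|F|$ is convex in $\log r$, and
\begin{equation}\label{eq:gradient}
|dF|(y)\le\frac2r\max_{B(y,r)}|F| .
\end{equation}
Moreover, the $r$-neighborhood of $\hB_R$ lies in $\hB_{R+r}$.
\end{corollary}
\begin{proof}
Apply (a) to $\log(|F|^2+\epsilon)$ and let $\epsilon\to0$. Convexity for $F-F(y)$ gives \eqref{eq:gradient}. Finally, $(|F|^2)_r$ is psh, so on $\hB_R$ it is at most $\|F\|^2_{R+r}$.
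\end{proof}

\section{Chern Laplacian}\label{sec:laplacian}

We have no pointwise upper bound for the Laplacian of the distance. Its place is taken by the following inequality.

\begin{lemma}\label{lm:hardy}
Let $\Xi\in H^0(M,K_M^2)$. For a compactly supported Lipschitz function $\chi$ and a real function $W$, smooth near the support of $\chi$,
\[
\int\chi^2(\Delta W)\,e^W|\Xi|^2dV\le\int|\pd\chi|^2e^W|\Xi|^2dV .
\]
\end{lemma}
\begin{proof}
Let $\Xi_1,\dots,\Xi_k$ generate $K_M^2$, and put $b=|\Xi|^2+\epsilon\sum|\Xi_i|^2$. Then $b>0$ and $\Delta\log b\ge2s$. It suffices to prove the inequality for the measure $d\nu=e^Wb\,dV$. Write $d\nu=e^\ell d\lambda$ in coordinates, so that $\Delta\ell\ge\Delta W+s$. Set
\[
Y^i=e^{-\ell}\pd_{\bar j}(g^{i\bar j}e^\ell),\qquad Q=e^{-\ell}\pd_i\pd_{\bar j}(g^{i\bar j}e^\ell).
\]
These define a global vector field and its $\nu$-divergence. With $P^i=\pd_{\bar j}g^{i\bar j}$, contraction of the curvature of the cotangent bundle gives $\hat s=\pd_i\pd_{\bar j}g^{i\bar j}-|P|^2$. Expanding $Q$ and using \eqref{eq:scalars}, we find
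\[
Q=|Y|^2+\Delta\ell+\hat s\ge|Y|^2+\Delta W .
\]
On the other hand, $\int\chi^2Q\,d\nu=-2\int\chi\,Y^i\pd_i\chi\,d\nu\le\int(\chi^2|Y|^2+|\pd\chi|^2)\,d\nu$.
\end{proof}

Our cutoffs are solutions of a semilinear equation that blow up at the boundary.

\begin{lemma}\label{lm:large}
Let $D\Subset M$ be an open set with smooth boundary, and let $\delta_D$ be the distance to $\pd D$. There is a smooth function $w_D\ge0$ on $D$ with
\[
\Delta w_D=e^{w_D}-1,
\]
such that $w_D+2\log\delta_D$ and $\delta_D^k|\nabla^kw_D|$, $k\ge1$, are bounded. If $B(y,t)\subset D$ and $t\le1$, then $w_D(y)\le2\log(1/t)+C(y)$, with $C(y)$ independent of $D$.
\end{lemma}
\begin{proof}
Let $\chi$ be a defining function, positive on $D$. For large $C$, the function $C-2\log\chi$ is a supersolution and $\max(0,-C-2\log\chi)$ is a subsolution. So a solution exists between them. Rescaled interior estimates bound its derivatives. For the last claim compare $w_D$ with the supersolution $2\log\frac{Ct}{c^2t^2-|x|^2}$ on a coordinate ball centered at $y$.
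\end{proof}

\begin{lemma}\label{lm:mean}
Let $D$ be as above, let $h\colon M\to\C^n$ be holomorphic with $|h|\le1$ on $D$, and let $0<\epsilon\le1$. Suppose that $e^U$ is continuous on $\overline D$, and that $U$ is smooth with $\Delta U\ge0$ wherever it is finite. Then on $D$
\[
e^UJ_h^{2\epsilon}\le(C/\epsilon)^Ce^{2nw_D}\int_De^UdV,\qquad C=C(n).
\]
\end{lemma}
\begin{proof}
We may assume that $\int_De^UdV=1$ and $J=J_h\not\equiv0$. Put $p=1+\epsilon$ and $\Phi=U+\epsilon\log J^2-np\,w_D$. The set $S=\{\Phi\ge\max\Phi-1\}$ is compact in $D$, and $J>0$ on $S$. For $x\in\C^n$, let $G(x)$ be the maximum of $e^U/J^2$ on $S\cap h^{-1}(x)$, or $0$ if this set is empty. Then $G$ is bounded and upper semicontinuous, and $\int G\,d\lambda\le1$ by the area formula. On the closed ball of radius $2$ choose a smooth positive $G_1\ge G$ with integral at most $2$. Let $v$ be the smooth psh solution of
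\[
\det(v_{i\bar j})=G_1^{1/p}
\]
with zero boundary values~\cite{CKNS}. By Ko\l odziej's theorem~\cite{Kol}, solutions whose right side $\phi_0$ satisfies $\int\phi_0\log^{n+1}(e+\phi_0)\,d\lambda\le1$ are uniformly bounded. Since $\log^{n+1}(e+t)\le(C/\epsilon)^{n+1}(1+t^\epsilon)$, scaling gives $-\Lambda\le v\le0$ with $\Lambda=(C/\epsilon)^C$.

The function $\Phi+\Lambda^{-1}v\circ h$ attains its maximum on $S$. At that point, by the inequality of arithmetic and geometric means,
\[
np\,e^{w_D}\ge\Lambda^{-1}\Delta(v\circ h)\ge n\Lambda^{-1}\bigl(J^2G(h)^{1/p}\bigr)^{1/n}\ge n\Lambda^{-1}\bigl(e^UJ^{2\epsilon}\bigr)^{1/(np)} .
\]
Hence $\max\Phi\le np\log(p\Lambda)+1$.
\end{proof}

By Theorem~\ref{thm:hormander} with $\psi=0$, for some $l>0$ there are square integrable sections
\begin{equation}\label{eq:beta}
\beta_0,\dots,\beta_n\in H^0(M,K_M^{-l})
\end{equation}
such that $|\beta_0(o)|=1$ and $x_i=\beta_i/\beta_0$ are coordinates centered at $o$, unitary at $o$. We fix these sections.

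\begin{definition}
A holomorphic map $h\colon M\to\C^n$ is \emph{normalized} if $J_h(o)\ge1$. We put $m_h(R)=2+\log^+\|h\|_R$ and $m(R)=\inf m_h(R)$, the infimum being over normalized maps.
\end{definition}

The function $m$ is nondecreasing, and tends to infinity by \eqref{eq:gradient}. The point of the next theorem is that its errors are only logarithmic in $m$.

\begin{theorem}\label{thm:cutoff}
Let $R\ge1$ and $0<\delta\le1$. Let $h$ be normalized and $m=m_h(R+\delta)$. There is a smoothly bounded open set $D$, with $\hB_R\subset D\subset\hB_{R+\delta}$, such that for all $f\in\mc D(R)$ and $F\in\mc O(M)$
\begin{align}
\av{w_D}&\le C\log(m/\delta),\label{eq:w}\\
\av{\log^+|F|}&\le\log^+\int_{\hB_{R+\delta}}|F|\,dV+C\log(m/\delta).\label{eq:F}
\end{align}
The constant $C$ does not depend on $R,\delta,h,f,F$.
\end{theorem}
\begin{proof}
Put $t_k=2^{-k-1}\delta$ for $k\ge0$. Choose a smoothly bounded $D_k$ between the neighborhoods of $\hB_R$ of radii $3t_k/4$ and $t_k$. Set $w_k=w_{D_k}$ and $D=D_0$. Let $\tilde h=h/\|h\|_{R+\delta}$ and $J=J_{\tilde h}$. Then $J(o)\ge e^{-nm}$, and $J\le(C/\delta)^n$ on $D$ by Corollary~\ref{cor:three}. The section $\Xi=\beta_0(d^n\tilde h)^{l+2}$ of $K_M^2$ therefore satisfies $\int_D|\Xi|^2dV\le(C/\delta)^C$.

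Let $a=4n+m$. Take $0\le\chi\le1$ compactly supported in $D_k$, equal to $1$ on $D_{k+1}$, with Lipschitz constant $8/t_k$. Apply Lemma~\ref{lm:hardy} to $\chi^{a+1}$ and $W=aw_k$. For $G=\chi^2e^{w_k}$ this gives
\[
\int G^{a+1}|\Xi|^2dV\le Cat_k^{-2}\int G^a|\Xi|^2dV .
\]
By H\"older's inequality,
\[
\int_{D_{k+1}}e^{aw_k}|\Xi|^2dV\le(Cat_k^{-2})^a(C/\delta)^C .
\]
Now apply Lemma~\ref{lm:mean} on $D_{k+1}$ with $U=aw_k+\log|\Xi|^2$ and $\epsilon=1$. Writing $\Psi=\log(|\Xi|^2J^2)$, we obtain on $\hB_R$
\[
w_k\le\frac{2n}a\,w_{k+1}+\log(Cat_k^{-2})+\frac1a\bigl(C\log(C/\delta)-\Psi\bigr).
\]
Here $2n/a\le1/2$, and at each point of $\hB_R$ we have $w_k=O(k)$ by Lemma~\ref{lm:large}. Iteration gives
\[
w_0\le C\log(m/\delta)-\frac{\Psi}{a-2n}\quad\text{on }\hB_R .
\]
Since $\Psi$ is psh, $\av\Psi\ge\Psi(o)\ge-Cm$. This proves \eqref{eq:w}.

Finally, Lemma~\ref{lm:mean} with $U=\log|F|$ and $\epsilon=1/m$ yields
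\[
\log^+|F|\le\log^+\int_D|F|\,dV+C\log m+2nw_0+\frac2m\log\frac{(C/\delta)^n}J .
\]
Taking means and using $\av{\log J}\ge-nm$, we get \eqref{eq:F}.
\end{proof}

\section{Holomorphic Discs}\label{sec:discs}

In this section we prove that, at suitable scales, $m$ is comparable to the logarithm of
\[
\kappa(R)=\sup\{|f'(0)|:f\in\mc D(R)\}.
\]
The Cauchy estimate for $h\circ f$ gives one inequality at once:
\begin{equation}\label{eq:easy}
\log^+\kappa(R)\le Cm(R),\qquad R\ge1 .
\end{equation}

By the Wiener-Masani factorization theorem~\cite{WM} (see also~\cite[Lemma 4.1]{DGX}), for each disc $f$ the bundle $f^*TM$ has a holomorphic frame $e_1,\dots,e_n$ that is smooth on $\overline\D$ and unitary on $\pd\D$. A combination of the dual frame with a constant unit vector of coefficients has norm $1$ on $\pd\D$, hence at most $1$ inside. Consequently:
\begin{equation}\label{eq:extend}
\text{each }v\in T_{f(a)}M\text{ extends to a holomorphic section }\xi\text{ with }|\xi|\le|v|\text{ on }\pd\D .
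\end{equation}
Put $\mc T(f)=\log|e_1\wedge\dots\wedge e_n|(0)$. Equivalently, for any nowhere vanishing holomorphic section $\sigma$ of $f^*K_M$, the number $\mc T(f)$ is the boundary mean of $\log|\sigma|$ minus $\log|\sigma(0)|$. Let $\mc T(R)$ be the supremum of $\mc T(f)$ over $\mc D(R)$. It is finite, because $K_M$ has a global section not vanishing at $o$.

Embed $M$ properly in a Euclidean space, and let $\pi$ be a holomorphic retraction of a neighborhood onto $M$. For a holomorphic section $\xi$ of $f^*TM$, smooth up to the boundary, set
\begin{equation}\label{eq:deform}
f_\tau=\pi(f+\tau\xi)=f+\tau\xi+O(|\tau|^2).
\end{equation}
If $f(\pd\D)$ lies in a fixed compact set and $|\xi|\le C$ on $\pd\D$, then by the maximum principle $f_\tau$ is defined for $|\tau|\le\tau_0$. Both $\tau_0$ and the error term are uniform in $f$ and $\xi$.

\begin{lemma}\label{lm:harnack}
Let $F\in\mc O(M)$, $0<\eta<1$, and $R'>d(y_0,y)/\eta$. Then
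\[
\log|F(y)|\le\frac{1+\eta}{1-\eta}\,\sup\bigl\{\av{\log^+|F|}:f(0)=y_0,\ f(\pd\D)\subset B(y_0,R')\bigr\}.
\]
\end{lemma}
\begin{proof}
Start with the constant disc $y_0$ and repeat the following step. Let $v$ be a unit vector at $f(\eta)$ pointing to $y$ along a minimal geodesic. Extend it by \eqref{eq:extend}, multiply the extension by $\zeta/\eta$, and apply \eqref{eq:deform} with a small $\tau>0$. The center stays fixed, $f(\eta)$ gets closer to $y$ by $\tau-O(\tau^2)$, and the boundary moves by at most $\tau/\eta+O(\tau^2)$. Letting $\tau\to0$, we obtain admissible discs with $f(\eta)$ arbitrarily close to $y$. The Poisson inequality finishes the proof.
\end{proof}

Together with \eqref{eq:F}, the lemma shows that for $R\ge1$, $0<\delta\le R$ and any normalized $h$,
\begin{equation}\label{eq:supbound}
\log^+\|F\|_R\le\frac{CR}\delta\Bigl(\log^+\int_{\hB_{R+2\delta}}|F|\,dV+\log\frac{m_h(R+2\delta)}{\min(\delta,1)}\Bigr).
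\end{equation}

\begin{lemma}\label{lm:sequence}
There is a sequence $R_j\to\infty$ with $m(\lambda R_j)\le2\lambda^3m(R_j)$ for all $\lambda\ge1$.
\end{lemma}
\begin{proof}
By Proposition~\ref{prop:stein} and Theorem~\ref{thm:hormander}, some normalized $h$ satisfies $\int|h|^2e^{-k\phi}dV<\infty$ for some $k$. Apply \eqref{eq:supbound} to $F=h_i^2$. For $\delta\le1$ we get
\[
m_h(R)\le\frac{CR}\delta\Bigl(R+\log\frac{m_h(R+2\delta)}\delta\Bigr)\le\frac18m_h(R+2\delta)+\frac{CR^2}{\delta^2}.
\]
Iterating with $\delta=1,\frac12,\frac14,\dots$ gives $m(R)\le m_h(R)\le CR^2$. Now choose $R_j\ge j$ at which $m(R)/R^3$ is at least half of its supremum over $[j,\infty)$.
\end{proof}

We fix this sequence and write $m_j=m(R_j)$.

\begin{proposition}\label{prop:second}
For $R\ge1$ we have $\mc T(R)\le n\log\kappa(R+1)+C\log m(R+1)$.
\end{proposition}
\begin{proof}
Take $D$ from Theorem~\ref{thm:cutoff}, with $\delta=1$ and $m_h(R+1)\le m(R+1)+1$. Put $w=w_D$ and $\kappa=\kappa(R+1)$. On the discs with $f(0)=o$ and $f(\pd\D)\subset D$ consider
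\[
\Phi(f)=\frac2n\mc T(f)-\av w+\kappa^{-2}|f'(0)|^2 .
\]
These discs belong to $\mc D(R+1)$, so $\Phi$ is bounded above. Given $f$, let $q$ be the outer function with $|q|=e^{-w\circ f/2}$ on $\pd\D$. Deform $f$ by \eqref{eq:deform} along each of the sections $\xi_i=\zeta qe_i$. Since $|q|\le C(D)\delta_D\circ f$ on $\pd\D$, the boundary stays in $D$ for $|\tau|\le\tau_0$, with $\tau_0$ independent of $f$. We average the change of each term of $\Phi$ over $i$ and over $\arg\tau$.

The first term does not decrease. Indeed, $d\pi_{f+\tau\xi_i}$ carries $e_1,\dots,e_n$ to a frame along $f_\tau$ that is holomorphic in $(\zeta,\tau)$ and independent of $\tau$ at $\zeta=0$. Using the dual $n$-form in the definition of $\mc T$, we see that $\mc T(f_\tau)$ is subharmonic in $\tau$.

The mean of $w$ increases by
\[
\frac{|\tau|^2}n\av{e^{-w}\Delta w}+O(|\tau|^3)\le\frac{|\tau|^2}n+O(|\tau|^3).
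\]
The error is uniform in $f$ by the derivative bounds in Lemma~\ref{lm:large}.

Finally, $f_\tau'(0)=f'(0)+\tau q(0)e_i(0)$. By Hadamard's inequality, $|f'(0)|^2$ increases by
\[
\frac{|\tau|^2}n|q(0)|^2\sum_i|e_i(0)|^2\ge|\tau|^2e^{-\av w+2\mc T(f)/n}\ge|\tau|^2e^{\Phi(f)-1}.
\]
Choose $f$ with $\Phi(f)\ge\sup\Phi-|\tau|^3$ and let $\tau\to0$. We find $\sup\Phi\le2\log\kappa+1$. The claim now follows from \eqref{eq:w}.
\end{proof}

\begin{theorem}\label{thm:scale}
For large $j$ we have $\log\kappa(5R_j)\ge cm_j$. Moreover, for each $\lambda\ge1$ there are sections $\sigma_j\in H^0(M,K_M^l)$ with $|\sigma_j(o)|=1$ and
\[
\log\|\beta_i\sigma_j\|_{\lambda R_j}\le C(\lambda)\,m_j,\qquad0\le i\le n .
\]
\end{theorem}
\begin{proof}
Let $R\ge1$, and let $X$ be a connected Stein open set with $\hB_{3R}\subset X\subset\hB_{4R}$. Let $t(y)\ge0$ be the supremum of $\mc T(f)$ over the discs in $X$ that are centered at $y$ and holomorphic near $\overline\D$. Poletsky's theorem~\cite{Rosay} states that, for a continuous function on a connected complex manifold, the infimum of its boundary means over such discs with a given center is psh or identically $-\infty$. Apply it to $-\log|e|$ on $K_M|_X$ with the zero section removed. The infimum at a point $e$ over $y$ is $-\log|e|-t(y)$, and $t(o)\le\mc T(4R)<\infty$. Hence $\ddb(-2t)\ge\rho$.

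Apply Theorem~\ref{thm:hormander}(b) with $\psi=-2kt\le0$, where $k$ is large and independent of $R$. After Oka-Weil approximation we get $\sigma\in H^0(M,K_M^l)$ with
\[
|\sigma(o)|=1,\qquad\int_{\hB_{3R}}|\sigma|^2dV\le Ce^{2k\mc T(4R)} .
\]
The Cauchy-Schwarz inequality bounds the $L^1$ norms of the functions $\beta_i\sigma$. By \eqref{eq:supbound} with $\delta=R$ and Proposition~\ref{prop:second},
\[
\log^+\|\beta_i\sigma\|_R\le C\bigl(\log^+\kappa(5R)+\log m(5R)\bigr).
\]
With $R=\lambda R_j$ and \eqref{eq:easy}, this proves the second claim. The map $(\beta_1\sigma,\dots,\beta_n\sigma)$ is normalized, so $m(R)$ obeys the same bound. Since $\log m(5R_j)=o(m_j)$, the first claim follows.
\end{proof}

\section{Algebra of Tame Functions}\label{sec:algebra}

In this section we show that $M$ is covered by affine algebraic varieties with a common function field.

\begin{definition}
A psh function $u$ is \emph{tame} if $\max_{B_{\lambda R_j}}u^+=O(m_j)$ for each $\lambda\ge1$. Let $A$ be the algebra of all $F\in\mc O(M)$ with $\log|F|$ tame. We put $\deg F=\limsup_j m_j^{-1}\log^+\|F\|_{6R_j}$.
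\end{definition}

By \eqref{eq:supbound}, a holomorphic function $F$ lies in $A$ as soon as $\log^+\int_{\hB_{\lambda R_j}}|F|\,dV=O(m_j)$ for each $\lambda$. In that case
\begin{equation}\label{eq:degree}
\deg F\le C\limsup_j m_j^{-1}\log^+\int_{\hB_{18R_j}}|F|\,dV .
\end{equation}
The next lemma uses strict positivity. It says that a single long disc forces all functions to grow.

\begin{lemma}\label{lm:growth}
Let $0\ne F\in\mc O(M)$, $r\ge2$ and $\kappa(R)>1$. Then
\[
\log\frac{\|F\|_{r+1}}{\|F\|_r}\le\frac{C(r)}{\log\kappa(R)}\,\log\frac{\|F\|_{R+r+3}}{\|F\|_{r+3}} .
\]
\end{lemma}
\begin{proof}
Let $u=\frac12\log(|F|^2+\epsilon)$ and $\alpha=u_{r+1}(o)-u_r(o)$. For $y\in B_1$ we have $u_{r+2}(y)-u_{r-1}(y)\ge\alpha$. By Proposition~\ref{prop:sup}, $\ddb u_{r+3}\ge c(r)\alpha\,\omega$ in the interior of $B_1$. Let $\theta\le0$ be supported near $o$, smooth away from $o$, and equal to $\log|x|$ close to $o$. After decreasing $c=c(r)$, the function $u_{r+3}+c\alpha\theta$ is psh on $M$. For $f\in\mc D(R)$, the function $(u_{r+3}+c\alpha\theta)\circ f-c\alpha\log|\zeta|$ is then subharmonic. Therefore
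\[
u_{r+3}(o)+c\alpha\log|f'(0)|\le u_{R+r+3}(o).
\]
Take the supremum over $f$ and let $\epsilon\to0$.
\end{proof}

\begin{proposition}\label{prop:A}
The algebra $A$ separates points and gives local coordinates everywhere. We have $\dim\{F\in A:\deg F\le d\}\le C(1+d)^n$. The fraction field of $A$ is finitely generated, of transcendence degree $n$.
\end{proposition}
\begin{proof}
Suppose that $F^{(j)}\to F\ne0$ locally uniformly along a subsequence, and $\log\|F^{(j)}\|_{6R_j}\le(d+o(1))m_j$. Lemma~\ref{lm:growth} with $R=5R_j$ and Theorem~\ref{thm:scale} give $\log(\|F\|_3/\|F\|_2)\le Cd$. By Corollary~\ref{cor:three},
\begin{equation}\label{eq:order}
\operatorname{ord}_oF\le Cd .
\end{equation}
For constant sequences this gives the dimension bound. The main task is to find a nonconstant element of $A$.

Take $\sigma_j$ from Theorem~\ref{thm:scale} with $\lambda=6$, and put $N_j=\|\beta_0\sigma_j\|_2\ge1$. By Lemma~\ref{lm:growth}, the functions $\beta_0\sigma_j/N_j$ are locally bounded. Hence so are the sections $\sigma_j/N_j$, and a subsequence converges to some $\sigma\ne0$. Put $G_i=\beta_i\sigma$. By \eqref{eq:order}, the polynomials of degree at most $d$ in $G_0,\dots,G_n$ span a space of dimension $O(d^n)$. So the $G_i$ satisfy a nontrivial polynomial relation. Since $G_i=x_iG_0$ for $i\ge1$ and the $x_i$ are algebraically independent, all $G_i$ are algebraic over $\C(x_1,\dots,x_n)$.

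We claim that every $F\in\mc O(M)$ algebraic over this field lies in $A$. Write
\[
\sum_{k=0}^pQ_k(\beta_0,\dots,\beta_n)F^k=0,
\]
where the $Q_k$ are homogeneous polynomials of the same degree and $Q_p\ne0$. Given $\lambda$, take $\sigma_j$ from Theorem~\ref{thm:scale} for $3\lambda$, and put $H_k=Q_k(\beta_0\sigma_j,\dots,\beta_n\sigma_j)$. Then $|H_pF|\le\sum|H_k|\le e^{Cm_j}$ on $B_{3\lambda R_j}$. Fix a small disc centered at $o$ on whose boundary $Q_p(1,x)$ does not vanish. By the maximum principle $|\beta_0\sigma_j|\ge1$ at some point $y_j$ of this boundary, so $|H_p(y_j)|\ge c$. For any disc $f$ centered at $y_j$ with boundary in $B_{3\lambda R_j}$,
\[
\av{\log^+|F|}\le\av{\log^+|H_pF|}+\av{\log^+|H_p|}-\log|H_p(y_j)|\le Cm_j .
\]
Lemma~\ref{lm:harnack} with $\eta=1/2$ gives $\log\|F\|_{\lambda R_j}\le Cm_j$, as claimed.

In particular, the nonconstant function $G_1$ lies in $A$. Let $u=\log(1+|G_1|^2)$. Then $u_1>u_{1/2}$ everywhere, so by Proposition~\ref{prop:sup} the function $u_2$ is continuous, strictly psh and tame. Theorem~\ref{thm:hormander}(a) with $\psi=ku_2$ and $k$ large gives functions with prescribed $1$-jets at any two points. Their squares satisfy the integral criterion above, so they lie in $A$.

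Finally, take algebraically independent $h_1,\dots,h_n\in A$. Suppose $F_1,\dots,F_k\in A$ are linearly independent over $\C(h)$. The products $F_ih^\alpha$, $|\alpha|\le d$, are linearly independent and have degree at most $d\max\deg h_i+\max\deg F_i$. Letting $d\to\infty$ in the dimension bound, we get a uniform bound on $k$. Hence the fraction field is a finite extension of $\C(h)$.
\end{proof}

Given $y_0\in M$, choose $h\in A^n$ with $d^nh(y_0)\ne0$. Choose also a square integrable section $\beta$ of some $K_M^{-p}$, $p\ge1$, with $\beta(y_0)\ne0$. By \eqref{eq:gradient}, the psh functions $\log|dh|$ and $\log J_h$ are tame. Hence $F_*=\beta\,(d^nh)^p$ lies in $A$, and $F_*(y_0)\ne0$.

\begin{lemma}\label{lm:approx}
Let $u$ be a tame psh function with $u(y_0)>-\infty$.
\begin{enumerate}
\item[(a)] There are finitely many $G_\alpha\in A$ with $|F_*|e^u\le(1+|h|)^{n+1}\sum|G_\alpha|$. Their degrees are bounded in terms of $h$, $\beta$ and $\limsup_j m_j^{-1}\max_{B_{18R_j}}u^+$.
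\item[(b)] Some $G\in A$ has $G(y_0)\ne0$ and $\int_M|G/F_*|^2e^{-2u}(1+|h|^2)^{-n-1}J_h^2\,dV<\infty$.
\end{enumerate}
\end{lemma}
\begin{proof}
Let $\mc H$ be the Hilbert space of holomorphic $n$-forms with
\[
\int_M|\sigma|^2e^{-2u}(1+|h|^2)^{-n-1}dV<\infty .
\]
To $\sigma\in\mc H$ assign the function $G=F_*\sigma/d^nh=\beta\sigma(d^nh)^{p-1}$. By the Cauchy-Schwarz inequality and \eqref{eq:degree}, $G$ lies in $A$ and its degree is bounded as stated. Thus $\dim\mc H<\infty$. Now apply Theorem~\ref{thm:ot} to $h-h(y)$ at a point $y$ with $d^nh(y)\ne0$. It gives $\sigma\in\mc H$ of norm at most $C(1+|h(y)|)^{n+1}$ with $|\sigma/d^nh|(y)=e^{u(y)}$. Expanding $\sigma$ in an orthonormal basis proves (a). Taking $y=y_0$ proves (b).
\end{proof}

\begin{theorem}\label{thm:local}
For every $y_0\in M$ there is $F\in A$ with $F(y_0)\ne0$ such that $A[1/F]$ is finitely generated and $M_F=\{F\ne0\}$ maps biholomorphically onto the affine variety $\Spec A[1/F]$.
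\end{theorem}
\begin{proof}
Take $G_\alpha$ from Lemma~\ref{lm:approx}(a) for $u=\log|dh|$, and $G$ from part (b) for $u=(n+1)\log J_h$. Let $A_0\subset A$ be a finitely generated subalgebra with the same fraction field, containing $h_i,F_*,G_\alpha,G$. A meromorphic function integral over $A$ is holomorphic and tame, so we may assume that $A_0$ is normal.

The natural map $\iota\colon M\to\Spec A_0$ is an immersion at $y_0$. A normal variety is locally analytically irreducible, so $\Spec A_0$ is smooth at $\iota(y_0)$ and $h$ is \'etale there. Choose $F\in A_0$ divisible by $F_*G$, with $F(y_0)\ne0$, such that $Y=\Spec A_0[1/F]$ is smooth and $h$ is \'etale on $Y$. Then $\iota\colon M_F\to Y$ is a local biholomorphism. It is injective, because the elements of $A$ separate points and are rational functions on $Y$.

We use completeness to prove surjectivity. Suppose that $a\in Y$ is a boundary point of $\iota(M_F)$. Let $B\Subset Y$ be a small ball around $a$ in the coordinates $h$. On $B\cap\iota(M_F)$, the choice of $G_\alpha$ and $G$ shows that $|dh|$ is bounded and that $1/J_h\in L^{2n+2}(d\lambda)$. The $g$-length of a Euclidean unit vector is at most $|dh|^{n-1}/J_h$.

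For $t>0$, extend the function $(t-d(o,\cdot))^+$ from $\iota(M_F)$ to $Y$ by zero. Since $B_t$ is compact, $\iota(B_t)\cap Y$ is closed in $Y$ and contained in $\iota(M_F)$. So the extension is locally Lipschitz. Its Euclidean gradient is bounded in $L^{2n+2}(B)$ independently of $t$. By Morrey's inequality its oscillation on $B$ is bounded independently of $t$. But it vanishes at $a$, and tends to infinity with $t$ at each point of $\iota(M_F)$. This contradiction shows that $\iota(M_F)=Y$.

The elements of $A$ are now holomorphic rational functions on $Y$, hence regular. So $A[1/F]=A_0[1/F]$.
\end{proof}

The following step is as in~\cite{De85}.

\begin{corollary}\label{cor:finite}
If $M$ has finite Betti numbers, then it is biholomorphic to a Zariski open subset of an affine variety.
\end{corollary}
\begin{proof}
Let $M'$ be a finite union of sets $M_{F_i}$ from Theorem~\ref{thm:local}. It is a Zariski open subset of $\Spec A_0$, for any finitely generated $A_0\subset A$ that contains the $F_i$ and satisfies $A_0[1/F_i]=A[1/F_i]$. In particular, $M'$ has finite Betti numbers. If the analytic set $Z=M\setminus M'$ has codimension $k$, then its number of components of codimension $k$ is $\dim H^{2k}(M,M';\Q)<\infty$. Adding finitely many sets $M_F$ therefore lowers $\dim Z$. After at most $n$ such steps $Z$ is empty.
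\end{proof}

\section{Geometry of Positive Griffiths Curvature}\label{sec:main}

We now determine the topology of $M$ by deforming polynomial curves. Fix a set $U=M_F$ from Theorem~\ref{thm:local} containing $o$. Fix $z=(z_1,\dots,z_N)\in A^N$, with $z_1=F$, that embeds $U$ as a closed subvariety of $\{z_1\ne0\}\subset\C^N$. A \emph{polynomial curve} is a holomorphic map $\gamma\colon\C\to M$ meeting $U$ such that $z\circ\gamma$ is a polynomial. Its \emph{degree} is that of $z\circ\gamma$. For each $G\in A$ the function $G\circ\gamma$ is rational and entire, hence a polynomial.

\begin{lemma}\label{lm:curves}
\begin{enumerate}
\item[(a)] Let $f_j\colon\D(0,r_j)\to M$ be holomorphic, $r_j\to\infty$. If $z\circ f_j$ converges locally uniformly to a polynomial $P$ with $P_1\ne0$, then $f_j$ converges to a polynomial curve.
\item[(b)] There are a nonconstant polynomial curve $\gamma$ with $\gamma(0)=o$ and an integer $q_0$ such that, for every $L$, we have $|z|\le|\zeta|^{q_0}$ on $B(\gamma(\zeta),L)$ once $|\zeta|$ is large enough.
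\end{enumerate}
\end{lemma}
\begin{proof}
(a) The maps converge in $U$ away from the zeros of $P_1$. Since $M$ is Stein, the maximum principle gives convergence across these zeros.

(b) By Theorem~\ref{thm:scale} there are $f_j\in\mc D(5R_j)$ with $|f_j'(0)|\ge e^{cm_j}$. Choose $r_j$ so that $\max_{|\zeta|\le1}|z(f_j(\zeta/r_j))-z(o)|=1$. Then $r_j\ge ce^{cm_j}$, while $|z\circ f_j|\le e^{Cm_j}$. By Hadamard's three circle theorem, a subsequence of $z(f_j(\zeta/r_j))$ converges to a nonconstant polynomial. Part (a) gives $\gamma$.

Let $u=\log(1+|z|^2)$, and apply Lemma~\ref{lm:approx}(a) to $u_L$ with $y_0=o$. The degree bound there is independent of $L$. So the $G_\alpha$ lie in one finite-dimensional space, and the polynomials $G_\alpha\circ\gamma$ have bounded degree. As $F_*\circ\gamma$ is a nonzero polynomial, the estimate follows.
\end{proof}

The next lemma strengthens \eqref{eq:extend}. Strict positivity near the center makes the section decay at a definite rate.

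\begin{lemma}\label{lm:section}
For each $R_0$ there are $c_1,C_1>0$ with the following property. Let $r\ge2$, and let $f\colon\overline\D(0,r)\to M$ be holomorphic and smooth up to the boundary. Assume that $f(0)\in B_{R_0}$ and $f(\D)\not\subset B(f(0),1)$. Then each $v\in T_{f(0)}M$ extends to a holomorphic section $\xi$ of $f^*TM$, smooth up to the boundary, such that $|\xi|\le C_1|v|$ on $|\zeta|=r$ and
\begin{equation}\label{eq:decay}
\frac1{\pi t^2}\int_{\D(a,t)}|\xi|\,d\lambda\le C_1|v|\,\frac{(|a|+t)^{1-c_1}}t\qquad\text{whenever }t\ge1,\ \D(a,t)\subset\D(0,r).
\end{equation}
\end{lemma}
\begin{proof}
We may assume $|v|=1$. Choose $\zeta_1\in\D$ such that $y_1=f(\zeta_1)$ is at distance $1$ from $f(0)$. Let $\theta\le0$ be supported in $B(y_1,1/2)$, smooth away from $y_1$, and equal near $y_1$ to the logarithm of a coordinate distance to $y_1$. We can arrange $\ddb\theta\ge-C\omega$, with $C$ depending only on $R_0$. By Griffiths positivity there is $c_1=c_1(R_0)\in(0,1/4)$ such that the singular metric
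\[
|\cdot|^2\,|\zeta-\zeta_1|^{4c_1}e^{-4c_1\theta\circ f}
\]
on $f^*TM$ is a smooth semipositive metric times $e^{-\psi}$, with $\psi$ subharmonic. On a Riemann surface Griffiths and Nakano semipositivity coincide. Put
\[
W_0=|\zeta-\zeta_1|^{4c_1}(1+|\zeta|^2)^{-1-c_1},\qquad W=W_0\,e^{-4c_1\theta\circ f}\ge W_0 .
\]
Let $I(t)$ be the minimum of $\int_{\D(0,t)}|\xi|^2W\,d\lambda$ over holomorphic sections with $\xi(0)=v$. Since $W(0)\le1$, Theorem~\ref{thm:ot} gives $I(r)\le C$. Let $\xi$ be the minimizer for $t=r$.

The monotonicity theorem for minimal $L^2$ integrals states that $I(t)/t^2$ is nonincreasing; see~\cite{BL}, and~\cite{GMY} for vector bundles. Hence
\[
\int_{t<|\zeta|<r}|\xi|^2W\,d\lambda\le I(r)-I(t)\le C(1-t^2/r^2).
\]
Near the boundary $W\ge cr^{-2}$. Letting $t\to r$, we see that the coefficients of $\xi$ in a frame unitary on the boundary lie in the Hardy space $H^2$, with mean square at most $C$. Replace them by Taylor polynomials of high degree. Now $\xi$ is smooth up to the boundary, and both $\int|\xi|^2W_0\,d\lambda$ and the boundary mean of $|\xi|^2$ are at most $C$.

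Let $q$ be the outer function with boundary modulus $(1+|\xi|^2)^{-1/2}$. Then $|q|\le1$ and $|q(0)|\ge c$. The section $q\xi/q(0)$ is bounded by $C$ on the boundary and satisfies the same weighted $L^2$ bound. Finally,
\[
\int_{\D(a,t)}W_0^{-1}d\lambda\le Ct^2(|a|+t)^{2-2c_1}\qquad(t\ge1),
\]
so \eqref{eq:decay} follows from the Cauchy-Schwarz inequality.
\end{proof}

Let $\mc LM$ be the space of loops based at $o$. Let $V$ be the preimage under $z$ of a small ball centered at $z(o)$, so that $\overline V$ lies in a coordinate ball in $U$. A path from $o$ to a point of $\overline V$ defines a loop, obtained by returning to $o$ along a coordinate segment.

\begin{theorem}\label{thm:loops}
For each $R_0$ there is an integer $q$ with the following property. Let $\Sigma$ be a finite complex and $\ell\colon\Sigma\to\mc LM$ a continuous family of loops in $B_{R_0-1}$. Then $\ell$ factors up to homotopy through an open subset of $\C^{N(q+1)}$. Moreover, the inverse of each loop of the family is homotopic to the loop defined by a segment of a polynomial curve of degree at most $q$.
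\end{theorem}

The essential point is that $q$ depends neither on $\Sigma$ nor on the lengths of the loops.

\begin{proof}
After a homotopy, the loops $\ell_\sigma\colon[0,1]\to B_{R_0}$ have a common Lipschitz constant $\Lambda\ge1$. Take $\gamma,q_0$ from Lemma~\ref{lm:curves} and $c_1,C_1$ from Lemma~\ref{lm:section}. Fix an integer $k>1/c_1$, and put $q=(k+1)q_0+1$ and $L=4C_1\Lambda$. Since $\gamma$ is proper, we can choose $b$ so large that the mean of $d(o,\gamma(b\zeta))$ over $\D$ exceeds $R_0+L+2$. For large $a>0$ set
\[
f_0(\zeta)=\gamma\bigl(b\zeta(1-\zeta/a)^k\bigr),\qquad t=a^{1-1/k}.
\]
As $a\to\infty$, we have locally uniformly
\begin{equation}\label{eq:limits}
f_0(\zeta)\to\gamma(b\zeta),\qquad f_0(a+t\zeta)\to\gamma(b(-\zeta)^k).
\end{equation}

\emph{Step 1: moving the center.} Let $r>4a$. We construct a continuous family of holomorphic maps $f_{\sigma,\vartheta}\colon\overline\D(0,r)\to M$, $(\sigma,\vartheta)\in\Sigma\times[0,1]$, with $f_{\sigma,0}=f_0$. The path $\vartheta\mapsto f_{\sigma,\vartheta}(0)$ will be a loop arbitrarily close to $\ell_\sigma$. For each member $f$ of the family, the function $d(f,f_0)$ will satisfy:
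\begin{enumerate}
\item[(1)] it is at most $L$ on $|\zeta|=r$;
\item[(2)] its mean over $\D$ is at most $L$;
\item[(3)] its mean over $\D(a,t)$ is at most $2La^{1/k-c_1}$.
\end{enumerate}
We proceed in small equal time steps $\tau$. Suppose the family is constructed up to time $\vartheta$, and that $f=f_{\sigma,\vartheta}$ has $f(0)=\ell_\sigma(\vartheta)$. There is a small tangent vector $\tau v_\sigma$, continuous in $\sigma$, with $\pi(f(0)+\tau v_\sigma)=\ell_\sigma(\vartheta+\tau)$ and $|v_\sigma|\le2\Lambda$. By (2), \eqref{eq:limits} and the choice of $b$, the set $f(\D)$ is not contained in $B_{R_0+1}$. So Lemma~\ref{lm:section} extends $v_\sigma$ to a section $\xi_\sigma$.

These sections can be chosen continuously in $\sigma$. Indeed, for $\sigma$ near $\sigma_0$, the section $d\pi_{f_{\sigma,\vartheta}}(\xi_{\sigma_0}+v_\sigma-v_{\sigma_0})$ takes the value $v_\sigma$ at $0$. It satisfies the three bounds we need with $3C_1\Lambda$ in place of $C_1|v|$. All these conditions are convex, so a partition of unity on $\Sigma$ applies.

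Continue the family by \eqref{eq:deform} for time $\tau$. By (1), all the maps have boundary in one compact set, so the errors in \eqref{eq:deform} add up to $O(\tau)$. For small $\tau$, conditions (1)--(3) therefore persist up to $\vartheta=1$.

\emph{Step 2: the point $f(a)$ stays near $o$.} By (1) and Lemma~\ref{lm:curves}(b), $|z\circ f|\le r^q$ for large $r$. Let $P_f$ be the Taylor polynomial of $z\circ f$ of degree $q$. The Cauchy estimates give
\begin{equation}\label{eq:taylor}
|z\circ f-P_f|\le C(a)/r\quad\text{on }\D(0,2a).
\end{equation}
Let $a\to\infty$, with $r$ sufficiently large depending on $a$. The bound in (3) tends to zero. By \eqref{eq:limits} and \eqref{eq:taylor}, the polynomials $P_f(a+t\zeta)$ converge in measure on $\D$ to $z(\gamma(b(-\zeta)^k))$, uniformly in $(\sigma,\vartheta)$. Their degrees are bounded, so they converge uniformly. We can thus fix $a$ so that, for all large $r$, every member $f$ has $f(a)\in V$ and the coefficients of $P_f$ are bounded independently of $r$.

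\emph{Step 3: factorization.} For a map $f$ with $f(0)=o$ and $f(a)\in\overline V$, let $[f]\in\mc LM$ be the loop defined by $f|_{[0,a]}$. The loop $[f_0]$ is contractible, being the image under $\gamma$ of a loop in $\C$. The squares $(\vartheta,\zeta)\mapsto f_{\sigma,\vartheta}(\zeta)$, $\zeta\in[0,a]$, show that $\sigma\mapsto\ell_\sigma^{-1}$ is homotopic to $\sigma\mapsto[f_{\sigma,1}]$.

Let $\mc P$ be the set of polynomial curves $\gamma'$ of degree at most $q$, with $\gamma'(0)=o$ and $\gamma'(a)\in\overline V$, whose coefficients obey the bound of Step 2. By Lemma~\ref{lm:curves}(a), the coefficients identify $\mc P$ with a compact subset of $\C^{N(q+1)}$, and $\gamma'\mapsto[\gamma']$ is continuous on it. Since $\mc LM$ is an absolute neighborhood retract, this map extends to a map $E\colon\mc W\to\mc LM$ on an open neighborhood $\mc W$ of $\mc P$.

As $r\to\infty$, the tail $z\circ f-P_f$ tends to zero on every compact set. By Lemma~\ref{lm:curves}(a), any sequence of maps $f_{\sigma,1}$ with $r\to\infty$ has a subsequence converging to an element of $\mc P$. So for large $r$, every $P_{f_{\sigma,1}}$ lies in $\mc W$, and $[f_{\sigma,1}]$ is uniformly close both to $E(P_{f_{\sigma,1}})$ and to some $[\gamma']$ with $\gamma'\in\mc P$. Uniformly close families of loops are homotopic. This proves both claims.
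\end{proof}

\begin{theorem}\label{thm:main}
Let $(M,g)$ be a complete, connected, noncompact Hermitian manifold of dimension $n$ with positive Griffiths curvature. Assume that $M$ is weakly pseudoconvex. Then
\begin{enumerate}
\item[(i)] $M$ is Stein and biholomorphic to a Zariski open subset of an affine algebraic variety;
\item[(ii)] $M$ is diffeomorphic to $\R^{2n}$;
\item[(iii)] if $n\le2$, then $M$ is biholomorphic to $\C^n$.
\end{enumerate}
\end{theorem}
\begin{proof}
We first show that $\pi_1(M)$ is finite. The group $\pi_1(U)$ is finitely generated and surjects onto $\pi_1(M)$. So every class has a representative in one fixed ball, and Theorem~\ref{thm:loops} represents it by a segment of a polynomial curve of degree at most $q$. Rescale the segment to $[0,1]$, and perturb it to a broken line $[0,\zeta]\cup[\zeta,1]$ whose image lies in $U$. Consider all pairs $(P,\zeta)$ in which $P$ is a polynomial of degree at most $q$ that maps this broken line into $z(U)$, with $P(0)=z(o)$ and $P(1)\in z(\overline V)$. They form a semialgebraic set, which has finitely many connected components. Each component determines one class in $\pi_1(M)$. Hence $\pi_1(M)$ is finite, and the universal cover $\widetilde M$ satisfies all our assumptions.

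By Theorem~\ref{thm:loops}, for each compact $K\subset\widetilde M$ containing the base point there is $i(K)$ such that, with any coefficients,
\begin{equation}\label{eq:vanish}
H_i(\mc LK)\to H_i(\mc L\widetilde M)\quad\text{is zero for }i>i(K).
\end{equation}

Next we show that $\widetilde M$ is rationally acyclic. Suppose a map $S^{2k+1}\to\widetilde M$ has infinite order in $\pi_{2k+1}$. By the Milnor-Moore theorem~\cite{MM}, the rational homology of the loop space is the enveloping algebra of its homotopy Lie algebra. So the polynomial algebra $H_*(\mc LS^{2k+1};\Q)$ injects into $H_*(\mc L\widetilde M;\Q)$, contradicting \eqref{eq:vanish}. Thus all odd rational homotopy groups vanish.

If some even one does not, let $2k$ be the lowest such degree. There is a map from the rationalization $\widetilde M_\Q$ to $K(\Q,2k)$ that is onto on $\pi_{2k}$. Its homotopy fiber has homotopy only in even degrees. The obstructions to a section therefore lie in the odd cohomology of $K(\Q,2k)$, which vanishes. So the polynomial ring $H^*(K(\Q,2k);\Q)$ injects into the cohomology of a finite-dimensional manifold, which is impossible. Hence $\widetilde M$ is rationally acyclic.

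By Corollary~\ref{cor:finite}, $\widetilde M$ is a quasi-affine variety, so it has the homotopy type of a finite complex. Its identity map is then homotopic to a map into a compact set. By \eqref{eq:vanish}, for each prime $p$ there is a largest $j$ with $H_j(\mc L\widetilde M;\mathbb F_p)\ne0$. Let $i$ be the largest degree with $H_i(\widetilde M;\mathbb F_p)\ne0$. In the spectral sequence of the path fibration, the term $E^2_{i,j}$ survives~\cite{Serre}. The path space is contractible, so $i=0$. Thus $\widetilde M$ is acyclic and simply connected, hence contractible. A nontrivial finite group cannot act freely on a contractible manifold, so $M=\widetilde M$. Together with Proposition~\ref{prop:stein}, this proves (i).

A smooth contractible algebraic curve is $\C$. Let $n=2$. Steps 1 and 2 of the proof of Theorem~\ref{thm:loops} apply equally to a path from $o$ to any point $y$. Letting $r\to\infty$, we obtain a nonconstant polynomial curve through $y$. So $M$ is covered by algebraic images of $\C$, and its logarithmic Kodaira dimension is $-\infty$. A smooth contractible algebraic surface is affine~\cite{Fujita}, and if its logarithmic Kodaira dimension is $-\infty$, it is $\C^2$~\cite{Fujita,MS}. This proves (iii), and also (ii) for $n\le2$.

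Let $n\ge3$, and take a strictly psh Morse exhaustion. Its critical points have index at most $n$. So $M$ is obtained from any regular superlevel set by attaching cells of dimension at least $n\ge3$. These superlevel sets are therefore connected and simply connected. By Stallings' theorem~\cite{Stallings}, a contractible manifold of real dimension at least $5$ that is simply connected at infinity is diffeomorphic to Euclidean space. This proves (ii).
\end{proof}

\begin{remark}
Positivity cannot be relaxed to semipositivity. The group $SL_2(\C)$ with an invariant metric is Stein, complete and Chern-flat, but it is not contractible.
\end{remark}

Combining Theorem~\ref{thm:main} with Mori's theorem~\cite{Mori}, we can treat the compact and noncompact cases together.

\begin{corollary}
A connected weakly pseudoconvex $n$-fold with a complete Hermitian metric of positive Griffiths curvature is quasi-projective. It is either biholomorphic to $\C P^n$ or diffeomorphic to $\C^n$. The only such surfaces are $\C P^2$ and $\C^2$.
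\end{corollary}

\begin{thebibliography}{99}
\bibitem{BL} B. Berndtsson, L. Lempert, \emph{A proof of the Ohsawa-Takegoshi theorem with sharp estimates}, J. Math. Soc. Japan 68 (2016).
\bibitem{CKNS} L. Caffarelli, J. J. Kohn, L. Nirenberg, J. Spruck, \emph{The Dirichlet problem for nonlinear second-order elliptic equations II}, Comm. Pure Appl. Math. 38 (1985).
\bibitem{CT} A. Chau, L.-F. Tam, \emph{On the complex structure of K\"ahler manifolds with nonnegative curvature}, J. Differential Geom. 73 (2006).
\bibitem{CTZ} B.-L. Chen, S.-H. Tang, X.-P. Zhu, \emph{A uniformization theorem for complete non-compact K\"ahler surfaces with positive bisectional curvature}, J. Differential Geom. 67 (2004).
\bibitem{DPS} V. Datar, V. P. Pingali, H. Seshadri, \emph{Uniformisation of complete K\"ahler surfaces with positive sectional curvature}, arXiv:2604.11220.
\bibitem{De85} J.-P. Demailly, \emph{Mesures de Monge-Amp\`ere et caract\'erisation g\'eom\'etrique des vari\'et\'es alg\'ebriques affines}, M\'em. Soc. Math. France 19 (1985).
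\bibitem{De12} J.-P. Demailly, \emph{Analytic Methods in Algebraic Geometry}, International Press, 2012.
\bibitem{DGX} Y.-H. Du, B. Guo, S.-Y. Xie, \emph{Analytic construction of rational curves on Fano manifolds}, arXiv:2609.11612.
\bibitem{Fujita} T. Fujita, \emph{On the topology of non-complete algebraic surfaces}, J. Fac. Sci. Univ. Tokyo Sect. IA Math. 29 (1982).
\bibitem{GW} R. E. Greene, H. Wu, \emph{On K\"ahler manifolds of positive bisectional curvature and a theorem of Hartogs}, Abh. Math. Sem. Univ. Hamburg 47 (1978).
\bibitem{GM} D. Gromoll, W. Meyer, \emph{On complete open manifolds of positive curvature}, Ann. of Math. 90 (1969).
\bibitem{Guan} Q. Guan, \emph{A proof of Saitoh's conjecture for conjugate Hardy $H^2$ kernels}, J. Math. Soc. Japan 71 (2019).
\bibitem{GMY} Q. Guan, Z. Mi, Z. Yuan, \emph{Boundary points, minimal $L^2$ integrals and concavity property V: vector bundles}, J. Geom. Anal. 33 (2023); arXiv:2206.00443.
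\bibitem{GZ} Q. Guan, X. Zhou, \emph{A solution of an $L^2$ extension problem with an optimal estimate and applications}, Ann. of Math. 181 (2015).
\bibitem{Kol} S. Ko\l odziej, \emph{The complex Monge-Amp\`ere equation}, Acta Math. 180 (1998).
\bibitem{LWY} D. Li, H. Wu, B. Yang, \emph{Holomorphic functions on complete Hermitian manifolds with flat Chern connection}, arXiv:2609.10159.
\bibitem{LSWZ} Y. Li, H. Sun, Z. Wang, X. Zhou, \emph{Disc functionals and rational curves}, arXiv:2611.30833.
\bibitem{Liu16} G. Liu, \emph{Three-circle theorem and dimension estimate for holomorphic functions on K\"ahler manifolds}, Duke Math. J. 165 (2016).
\bibitem{Liu19} G. Liu, \emph{On Yau's uniformization conjecture}, Camb. J. Math. 7 (2019).
\bibitem{MWY} Z. Miao, H. Wu, B. Yang, \emph{Holomorphic functions on a class of complete Hermitian manifolds}, arXiv:2608.01594.
\bibitem{MM} J. Milnor, J. Moore, \emph{On the structure of Hopf algebras}, Ann. of Math. 81 (1965).
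\bibitem{MS} M. Miyanishi, T. Sugie, \emph{Affine surfaces containing cylinderlike open sets}, J. Math. Kyoto Univ. 20 (1980).
\bibitem{Mok} N. Mok, \emph{An embedding theorem of complete K\"ahler manifolds of positive bisectional curvature onto affine algebraic varieties}, Bull. Soc. Math. France 112 (1984).
\bibitem{Mori} S. Mori, \emph{Projective manifolds with ample tangent bundles}, Ann. of Math. 110 (1979).
\bibitem{Nar} R. Narasimhan, \emph{The Levi problem for complex spaces II}, Math. Ann. 146 (1962).
\bibitem{OAI} OpenAI, \emph{Uniformization of complete K\"ahler manifolds with positive bisectional curvature}, preprint (2026), \url{https://github.com/openai/math}.
\bibitem{Rosay} J.-P. Rosay, \emph{Poletsky theory of disks on holomorphic manifolds}, Indiana Univ. Math. J. 52 (2003).
\bibitem{Serre} J.-P. Serre, \emph{Homologie singuli\`ere des espaces fibr\'es}, Ann. of Math. 54 (1951).
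\bibitem{SY} Y.-T. Siu, S.-T. Yau, \emph{Compact K\"ahler manifolds of positive bisectional curvature}, Invent. Math. 59 (1980).
\bibitem{Stallings} J. Stallings, \emph{The piecewise-linear structure of Euclidean space}, Proc. Cambridge Philos. Soc. 58 (1962).
\bibitem{Us19} Y. Ustinovskiy, \emph{The Hermitian curvature flow on manifolds with non-negative Griffiths curvature}, Amer. J. Math. 141 (2019).
\bibitem{Us20} Y. Ustinovskiy, \emph{On the structure of Hermitian manifolds with semipositive Griffiths curvature}, Trans. Amer. Math. Soc. 373 (2020); arXiv:1904.06810.
\bibitem{WM} N. Wiener, P. Masani, \emph{The prediction theory of multivariate stochastic processes I}, Acta Math. 98 (1957).
\bibitem{Wu} J. Wu, \emph{Conditional uniformization of K\"ahler surfaces}, arXiv:2609.18506.
\bibitem{Yu} C. Yu, \emph{Hessian comparison and eigenvalue estimate of almost Hermitian manifolds}, arXiv:1209.5990.
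\bibitem{YZ} C. Yu, C. Zhang, \emph{Three circle theorem on almost Hermitian manifolds and applications}, arXiv:2110.12566.
\end{thebibliography}
\end{document}
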